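\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{prob}[lemma]{Problem}

\newcommand{\E}{\mathbb{E}}
\newcommand{\comp}{\operatorname{comp}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\code}{\operatorname{code}}
\newcommand{\Dec}{\operatorname{Dec}}
\newcommand{\Test}{\operatorname{Test}}
\newcommand{\tO}{\tilde{O}}

\title{Deterministic Log-Space Connectivity\\ Almost as Fast as the Random Walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
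A random walk decides undirected $s$-$t$ connectivity with $O(\log n)$ bits of memory in $O(mn)$ steps. Reingold removed the randomness without increasing the space, but his running time is a polynomial of enormous degree. Does the derandomization have to be slow?

We show that it does not. For every $\varepsilon>0$ we give a deterministic algorithm that uses $O(\log n)$ bits of memory and runs in time $O((m+n)\,n^{1+\varepsilon})$ on graphs given by sorted adjacency arrays. For graphs of bounded degree the time is $O(n^{2+\varepsilon})$. The algorithm outputs a walk from $s$ to $t$ when there is one, and it also decides reachability in Eulerian directed graphs. This answers a question of Grossman and Liu.

The algorithm contracts the graph in a constant number of levels. Each level is described by a few short random seeds, and the quality of a seed can be measured deterministically in about quadratic time.
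\end{abstract}

\section{Introduction}

\subsection{The Price of Derandomizing the Random Walk}

Let $G$ be an undirected graph with $n$ vertices and $m$ edges. To decide whether $s$ and $t$ are connected, it suffices to walk at random from $s$ for $O(mn)$ steps \cite{AKLLR}. This takes logarithmic space. Reingold \cite{Rei} proved that logarithmic space is also enough for a deterministic algorithm.

The two algorithms are far apart in time. Reingold's algorithm turns $G$ into an expander through logarithmically many rounds, each multiplying the time by a large constant, and then enumerates all short paths. Grossman and Liu \cite{GL} point out that the exponent exceeds $10^9$ in some expositions. They give a much faster \emph{pseudo-deterministic} log-space algorithm for finding paths, with time $\tO(mn^3)$. They then ask whether a deterministic log-space algorithm for undirected or Eulerian connectivity can have low time complexity \cite[Problem 5.3]{GL}.

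Replacing the random walk by a pseudorandom one does not by itself preserve the time. The length of the walk, already about $n^2$ on a path, gets multiplied by the number of seeds. Even the non-explicit universal traversal sequences of \cite{AKLLR} have length about $n^3$ for graphs of bounded degree.

\subsection{Our Contribution}

We remove the randomness at the price of a constant factor in space and a factor $n^{\varepsilon}$ in time.

\begin{theorem}[Undirected connectivity]\label{thm:main}
For every $\varepsilon>0$ there is a deterministic algorithm that is given an undirected graph by sorted adjacency arrays, decides whether two vertices $s$ and $t$ are connected, and if so outputs a walk from $s$ to $t$. It uses $O(\log n)$ bits of space and runs in time $O((m+n)\,n^{1+\varepsilon})$.
\end{theorem}

The model of \cite{GL} does not assume that the arrays are sorted. In that model our time bounds grow by a factor of the maximum degree. The bound of Theorem \ref{thm:main} is then still $O(n^{2+\varepsilon})$ for bounded degree, and it is never more than $O((m+n)\,n^{2+\varepsilon})$.

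Theorem \ref{thm:main} follows from a statement about graphs that are presented implicitly. A \emph{matching} is a permutation that equals its inverse. Its edges are the pairs that it swaps.

\begin{theorem}[Graphs given by matchings]\label{thm:core}
Let $V_0$ be a set of $N$ points with names of $O(\log N)$ bits, which can be enumerated in time $\tO(N)$ and space $O(\log N)$. Let $G$ be the union of $D\le N^2$ matchings on $V_0$, each of which can be evaluated in space $O(\log N)$ and in a known time $\tau\le N^{O(1)}$. For every $\varepsilon>0$, connectivity of two points of $G$ can be decided, and a connecting walk output, deterministically in space $O(\log N)$ and time $O(N^{2+\varepsilon}D\tau)$.
\end{theorem}

\begin{corollary}[Simple paths and Eulerian graphs]\label{cor:euler}
Reachability in Eulerian directed graphs can be decided within the bounds of Theorem \ref{thm:main}. A simple path from $s$ to $t$ in an undirected graph, or a directed walk from $s$ to $t$ in an Eulerian graph, can be found deterministically in space $O(\log n)$ and time $O((m+n)\,n^{2+\varepsilon})$.
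\end{corollary}

The hidden constants depend on $\varepsilon$ and are very large. The results are asymptotic, and we make no claim of practicality.

\subsection{Related Work}

\paragraph{Space:}
Reingold's theorem followed a line of work that includes \cite{NSW}, and Trifonov \cite{Tri} independently obtained space $O(\log n\log\log n)$. Rozenman and Vadhan \cite{RV} gave a second proof, and Reingold, Trevisan and Vadhan \cite{RTV} extended the theorem to finding paths in Eulerian graphs. A recent preprint \cite{OAI} announces $\mathrm{L}=\mathrm{BPL}$. None of these works gives a small time exponent, and we do not use \cite{OAI}.

\paragraph{Time and space together:}
Randomized tradeoffs based on landmarks begin with Broder, Karlin, Raghavan and Upfal \cite{BKRU}. Kosowski \cite{Kos} uses Metropolis walks to obtain randomized time $\tO(n^2)$ in logarithmic space. Theorem \ref{thm:main} matches this up to $n^\varepsilon$ on sparse graphs, though not on dense ones. For Eulerian graphs, \cite{GL} find paths pseudo-deterministically in time $\tO(m^5n^3)$. We know of no published deterministic log-space algorithm whose time is close to any of these bounds.

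\paragraph{Techniques:}
Contraction in levels, with lower levels recomputed on demand, appears in \cite{BR,NSW}. Searching for seeds one at a time and storing them is the method of Nisan's $O(\log^2n)$-space simulation \cite{Nis}. Our walks are those of the INW generator and derandomized squaring \cite{INW,RV}, analyzed through quadratic forms as in \cite{MRSV}. We also use the reduction from spanning forests to connectivity \cite{NT}, Euler tours of forests \cite{CM}, the girth argument for greedy spanners \cite{ADDJS}, and random subproducts \cite{BCFLS}. We estimate the number of components by counting the small ones, as in \cite{CRT}. The main new steps are the amortized bound of Lemma \ref{lem:tour}, the short seed in Lemma \ref{lem:thin}, and a hierarchy in which the costs of searching for seeds add up instead of multiplying.

\section{Preliminaries}\label{sec:prelim}

We work on a random access machine with words of $O(\log n)$ bits, read-only input and write-only output. Space is counted in bits. Input graphs have no loops or parallel edges, but auxiliary graphs may have both. We write $\comp(H)$ for the number of components of $H$. The notation $\tO$ hides polylogarithmic factors.

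\begin{definition}[List]
A \emph{list} $Z$ on a set $V$ is a sequence of permutations of $V$, each given by routines for itself and its inverse. Its \emph{cost} is the sum, over its members, of their worst-case evaluation times. We regard $Z$ as the graph with edges $\{x,z(x)\}$ for $x\in V$ and $z\in Z$. For a map $\pi:V\to W$, we write $Z/\pi$ for the graph on $W$ with edges $\{\pi(x),\pi(z(x))\}$.
\end{definition}

\begin{lemma}[Splitting]\label{lem:split}
Let $f$ be a partial injection from a set of $\lambda$-bit names to itself. There are $2\lambda$ matchings whose edges together are the pairs $\{x,f(x)\}$ with $f(x)\ne x$. Each is evaluated with one call to $f$ or $f^{-1}$.
\end{lemma}

\begin{proof}
The matching $(i,c)$ swaps $x$ and $f(x)$ whenever bit $i$ of $x$ is $c$ and bit $i$ of $f(x)$ is not. These pairs are disjoint. Bit $i$ of the argument tells us whether to call $f$ or $f^{-1}$.
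\end{proof}

We use two standard facts. The first is obtained by taking an even power of the graphs in \cite{GG}.

\begin{fact}\label{fact:exp}
For every $\mu>0$ there is a power of four $g$ with the following property. On any number of vertices that is a power of four, there is a $g$-regular undirected multigraph whose walk matrix has all nontrivial eigenvalues in $[0,\mu]$. Neighbors are computable in linear space and polynomial time in the length of a vertex name.
\end{fact}

\begin{fact}[\cite{BeR}]\label{fact:tail}
Fix an even $k\ge4$. If $X$ is a sum of $k$-wise independent variables with values in $[0,1]$, then $\Pr[|X-\E X|\ge a]=O\big(((\E X+1)/a^2)^{k/2}\big)$.
\end{fact}

As usual, we obtain $k$-wise independent strings by evaluating a random polynomial of degree less than $k$ over a field of characteristic two. The next lemma is a consequence of Reingold's theorem, and we prove it in Appendix \ref{app:small}.

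\begin{lemma}\label{lem:small}
Suppose that a simple graph with names of $O(\log N)$ bits supports three queries: the degree of a vertex, its $i$-th neighbor, and the position of a given neighbor. Given a vertex $x$ and $q\le N^{O(1)}$, one can decide whether the component of $x$ has at most $q$ vertices, and if so whether $x$ is its least vertex. This takes space $O(\log N)$, $q^{O(1)}$ queries, and $\tO(q^{O(1)})$ further time.
\end{lemma}

\paragraph{Parameters.}
Fix $\eta\le1/10$ such that $1/\eta$ is an integer. A second constant $\delta>0$ is chosen at the very end. Let $Q$ be a power of two such that
\[
K=Q^{1/\eta}=\Theta(N^\delta).
\]
A \emph{seed} is a string of $O(\log K)$ bits. The constants in seed lengths and in the exponents of expressions $K^{O(1)}$ depend on $\eta$ but \emph{never on $\delta$}. All other constants may depend on both. We assume that $N$ is large, so each polylogarithmic factor that arises is much smaller than $Q$.

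\section{An Algorithm for Graphs Given by Matchings}\label{sec:alg}

\subsection{High Level Proof Idea for Theorem \ref{thm:core}}

We merge points in groups of about $K$, then merge the groups, and so on. Level $\ell$ has roughly $N/K^\ell$ points that still have to be merged, so there are constantly many levels. Nothing is stored except seeds. Suppose that an operation at level $\ell$ takes roughly $K^{2\ell}$ operations at level $0$. Then we can inspect every \emph{pair} of points of a level with roughly $N^2$ operations. That is enough to measure the quality of a seed deterministically, and there are only $K^{O(1)}$ seeds to compare.

The task is therefore to keep the slowdown per level close to $K^2$. There are two obstacles.

First, merging points does not reduce the number of edges. One permutation of the points turns into about $K^2$ matchings of the groups. We multiply these together into a few random products, each about $K^2$ times as expensive as one matching. Subsection \ref{sub:thin} shows that a single seed can specify products that lose very little connectivity.

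Second, the groups must be found locally and consistently. To form groups of size $b$ we can afford only about $b$ steps per point, while exploring $b$ points by a random walk may take $b^2$ steps. We use Kruskal's rule, which discards an edge if earlier edges connect its endpoints, and we also allow discarding it if both endpoints already lie in large components. If the endpoints are at distance $d$, walks of total length about $bd$ detect one of these two situations. By a girth argument, only about a $1/d$ fraction of the edges need longer walks. The average cost is thus $b\cdot K^{O(1)}$, with an absolute constant in the exponent. To absorb this last factor, we run the procedure many levels below the current one, where steps are cheaper.

\subsection{Testing whether a component is small}

In this subsection and the next, $H$ is a union of matchings $m_1,\dots,m_\Delta$ with $\Delta\le K$, on at most $N$ points with names of $O(\log N)$ bits. A \emph{step} is one evaluation of a matching plus polylogarithmic time. The letter $C$ denotes any integer constant that depends only on $\eta$. All procedures use $O(\log N)$ space.

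\begin{lemma}\label{lem:test}
Let $u\ne v$, and let $r,d\le K^C$ be powers of two. There is a procedure $\Test(u,v,r,d)$ that reads a seed and always takes $O(K^4rd)$ steps. Except with probability $K^{-C}$, it answers as follows.
\begin{enumerate}
\item[(a)] If the component of $u$ has at most $r$ vertices and does not contain $v$, it answers \emph{closed}.
\item[(b)] If the ball of radius $d$ around $u$ contains $v$ or has more than $Kr$ vertices, it answers \emph{open}.
\end{enumerate}
\end{lemma}

\begin{proof}
The procedure estimates a truncated return time to $u$. Let $T=K^3rd=2^k$. Choose a constant $\mu$, depending on $C$, such that $(1-\mu)^k\ge72/K$.

\medskip\noindent\textbf{The words:}
Let $\Sigma_0$ be an alphabet whose size $a$ is a power of four with $2(\Delta+3)\le a<8(\Delta+3)$. The first $\Delta$ letters act as the matchings and the others act as the identity. For $\sigma\in\Sigma_0$ let $w_\sigma$ be the one-letter word $\sigma$. Given $\Sigma_j$, place the expander of Fact \ref{fact:exp} on it and put $\Sigma_{j+1}=\Sigma_j\times[g]$. The word $w_{(\sigma,y)}$ is $w_\sigma$ followed by the reverse of $w_{\sigma'}$, where $\sigma'$ is the $y$-th neighbor of $\sigma$. Then $|\Sigma_k|=K^{O(1)}$. The words indexed by $\Sigma_k$ have length $T$, and any one letter can be computed in polylogarithmic time by descending the recursion.

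\medskip\noindent\textbf{A trial:}
Choose $\sigma\in\Sigma_k$ and $i\in\{0,\dots,T-1\}$ uniformly. Put a token on $u$ at time $i$, and apply letters $i+1,i+2,\dots,T$ of $w_\sigma$. Stop as soon as the token is on $u$ or $v$ after a letter. If it stops on $u$, the trial \emph{returns} and its score is the number of letters applied. Otherwise its score is $T$.

\medskip\noindent\textbf{In case (a) the mean score is at most $2r$:}
Fix $\sigma$. Two trials $i<i'$ that have not returned by a given time are on different vertices at that time. Otherwise, since letters act as permutations, trial $i$ would have been on $u$ at time $i'$. So at most $r$ trials apply any one letter, and at most $r$ trials never return. The $T$ scores add up to at most $2rT$.

\medskip\noindent\textbf{In case (b) the mean score is at least $8r$:}
For the analysis, attach complete binary trees of depth $k$ rooted at $u$ and at $v$. Split their edges into three matchings, and let three of the spare letters act as these matchings. Let $S$ be the tree at $u$, including $u$, and let $f$ be its indicator vector. Let $U_\sigma$ be the permutation matrix of $w_\sigma$ in the enlarged graph. Put $P_j=\E_{\sigma\in\Sigma_j}U_\sigma$ and $M_j=I-P_j$.

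Suppose that $w_\sigma$, with $\sigma\in\Sigma_k$, carries a vertex of $S$ out of $S$. At the last time $i$ at which this trajectory is in $S$, it is on $u$. Different vertices give different times $i$. The trial $(\sigma,i)$ follows the trajectory until it reaches $v$ or runs out of letters, so it scores $T$. Hence the mean score is at least the expected number of vertices carried out of $S$, which is $f^\top M_kf$.

The matrix $P_0$ is symmetric. It is positive semidefinite because at least half of the letters act trivially. Also $P_{j+1}=\E\,U_{\sigma'}^\top U_\sigma$ over a random edge $(\sigma,\sigma')$ of the expander. Fact \ref{fact:exp}, applied to the vector-valued function $\sigma\mapsto U_\sigma x$ for each vector $x$, gives
\[
0\preceq P_{j+1}\preceq(1-\mu)P_j^2+\mu I .
\]
Let $\phi_q(x)=qx/(1+(q-1)x)$. Since $2x-x^2\ge\phi_2(x)$ on $[0,1]$, we get $M_{j+1}\succeq(1-\mu)\phi_2(M_j)$. The function $\phi_2(x)=2-2(1+x)^{-1}$ is operator monotone on $[0,\infty)$. Moreover $\phi_2(cx)\ge c\phi_2(x)$ for $0\le c\le1$, and $\phi_2\circ\phi_q=\phi_{2q}$. By induction $M_k\succeq(1-\mu)^k\phi_T(M_0)$. As $\phi_T(x)\ge Tx/(1+Tx)$, diagonalizing $M_0$ gives
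\[
f^\top M_kf\ \ge\ (1-\mu)^k\min_{y}\big(\|f-y\|^2+T\,y^\top M_0y\big).
\]
Here $y^\top M_0y$ is $1/a$ times the sum of the squared differences of $y$ across all edges.

We claim that the minimum is at least $Kr/9$. Suppose $\|f-y\|^2<Kr/9$. Then $y$ differs from $f$ by $1/3$ or more on fewer than $Kr$ vertices. The set $S$ has at least $Kr$ vertices. In case (b), at least $Kr$ vertices outside $S$ lie within distance $d+k$ of $u$. So $y$ changes by at least $1/3$ along some path of length at most $d+2k$. By Cauchy--Schwarz,
\[
T\,y^\top M_0y\ge\frac{T}{9a(d+2k)}\ge\frac{Kr}{9},
\]
because $a(d+2k)\le K^2d$. This proves the claim, and the mean score is at least $(72/K)(Kr/9)=8r$.

\medskip\noindent\textbf{The procedure:}
Run $KT/r$ trials that are $k'$-wise independent, for a large even constant $k'$. Answer open as soon as the total score reaches $4KT$, and answer closed if it never does. This takes at most $5KT$ steps. The total score of all the trials, divided by $T$, has mean at most $2K$ in case (a) and at least $8K$ in case (b). By Fact \ref{fact:tail}, the error probability is $O(K^{-k'/2})$.
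\end{proof}

\subsection{A tour with few cycles}

Let $U$ be the vertex set of $H$. A \emph{dart} is an element of $U\times\mathbb{Z}_\Delta$.

\begin{lemma}\label{lem:tour}
Let $b\le K^C$ be a power of two. A seed determines a permutation $\rho$ of the darts that changes the first coordinate only along edges of $H$. It has the following properties.
\begin{enumerate}
\item[(a)] For every seed and every dart $\omega$, computing $\rho(\omega)$ and $\rho^{-1}(\omega)$ takes $O(K^5b^2)$ steps.
\item[(b)] The expected sum of these numbers of steps over all darts is $\tO(K^6b|U|)$.
\item[(c)] The expected number of cycles of $\rho$ is at most $\comp(H)+2|U|/b$.
\end{enumerate}
The computation stays in the component of $\omega$ and does not depend on $U$. Hence (b) and (c) also hold for any union of components of $H$.
\end{lemma}

\begin{proof}
Order the edges lexicographically by their endpoints and the index of their matching. Let $H_e$ consist of the edges before $e$. It is again a union of $\Delta$ matchings, each evaluated in one step. Algorithm \ref{alg:edge} accepts or rejects each edge, using the same seed for all tests.

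\begin{algorithm}[ht]
\caption{Deciding the edge $e=\{u,v\}$. All tests run in $H_e$.}\label{alg:edge}
\begin{algorithmic}[1]
\For{$d=1,2,4,\dots,b$}
\If{$\Test(u,v,d,Kd)$ or $\Test(v,u,d,Kd)$ answers closed} accept and stop.
\EndIf
\If{$\Test(u,v,b,d)$ and $\Test(v,u,b,d)$ both answer open} reject and stop.
\EndIf
\EndFor
\State Reject.
\end{algorithmic}
\end{algorithm}

Put $\rho(x,i)=(m_i(x),i+1)$ if $m_i$ has an accepted edge at $x$, and $\rho(x,i)=(x,i+1)$ otherwise. This is an involution followed by a shift, so it is a permutation for every seed. Round $d$ takes $O(K^5bd)$ steps, which proves (a).

Call $e$ \emph{bad} if one of the $O(\log b)$ tests listed for it violates (a) or (b) of Lemma \ref{lem:test}, and \emph{good} otherwise. With a large enough constant in that lemma, an edge is bad with probability at most $1/(Kb)$. The expected number of bad edges is then at most $|U|/(2b)$.

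Call $e$ a \emph{forest edge} if its endpoints lie in different components of $H_e$, and call those components its \emph{sides}. The forest edges form a spanning forest of $H$. We need two counting bounds.

\medskip\noindent\textbf{At most $|U|/d$ forest edges have both sides larger than $d$:}
Insert the edges in order, and call a component large if it has more than $d$ vertices. Each edge in question lowers the number of large components by one. That number rises only when two small components merge into a large one. A vertex takes part in at most one such merge, so there are at most $|U|/d$ of them.

\medskip\noindent\textbf{Only $\tO(\Delta|U|/d)$ non-forest edges $e$ have endpoints at distance more than $d$ in $H_e$:}
This is trivial if $d<4\log N$, so assume otherwise. Let $F$ consist of these edges and all forest edges. The last edge of a cycle in $F$ is not a forest edge, so every cycle of $F$ is longer than $d+1$.

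Take balls $B_0\subseteq B_1\subseteq\cdots$ around any vertex of $F$. Some $j<d/2$ satisfies $|B_{j+1}|\le N^{2/d}|B_j|$, and $N^{2/d}=1+O(\log N/d)$. The ball $B_j$ induces a tree, and $\tO(\Delta|B_j|/d)$ edges leave it. Remove $B_j$ and repeat in what remains. This turns $F$ into a forest by deleting $\tO(\Delta|U|/d)$ edges. Since $F$ contains a spanning forest of $H$, the number of its other edges is no larger.

\medskip\noindent\textbf{Proof of (b):}
Consider a good edge that is undecided after round $d$. If it is a forest edge, both sides are larger than $d$, by line 2. Otherwise its endpoints are at distance more than $d$ in $H_e$, by line 3. So $\tO(\Delta|U|/d)$ good edges enter round $2d$, and every round costs $\tO(K^6b|U|)$ steps over all good edges. By (a), the bad edges add $O(K^5b|U|)$ steps in expectation.

\medskip\noindent\textbf{Proof of (c):}
If $u$ and $v$ are connected in $H_e$, the ball of radius $Kd$ around either one contains the other or has more than $Kd$ vertices. So every accepted good edge is a forest edge. A good forest edge is rejected only if both sides are larger than $b$. Thus, if there are $\beta$ bad edges, the accepted good edges form a forest with at most $\comp(H)+|U|/b+\beta$ trees.

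With no accepted edges, $\rho$ has one cycle per vertex. Accepting an edge composes $\rho$ with a transposition. This merges two cycles if the transposed darts lie on different cycles, and otherwise splits one cycle in two. So the accepted good edges give one cycle per tree, and the accepted bad edges add at most $\beta$ cycles. Taking expectations proves (c).
\end{proof}

\subsection{Thinning a list}\label{sub:thin}

We next shorten a list while nearly preserving its components. Independent random products would do this, but describing them would take about $\log^2K$ bits. The following lemma, proved in Appendix \ref{app:span}, lets us use a constant number of pairwise independent batches instead.

\begin{lemma}\label{lem:span}
Let $(E_\sigma)$ be a finite family of subspaces of a finite-dimensional real vector space $E$. Suppose that $k$ independent uniform samples from the family span $E$ with probability at least $1/2$. Then for every subspace $F_0$ and pairwise independent uniform $\sigma_1,\dots,\sigma_J$,
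\[
\E\,\codim(F_0+E_{\sigma_1}+\dots+E_{\sigma_J})\le\frac{2k}{J}\codim F_0 .
\]
\end{lemma}

\begin{lemma}[Thinning]\label{lem:thin}
Let $Z$ be a list on $V$ of length $M\le N^{O(1)}$. A seed $\gamma$ determines a list $Z^\gamma$ of length $O(Q^3)\lceil M/K^3\rceil$ and cost $\tO(Q^3)\cost(Z)$, whose members are products of members of $Z$. For every $\pi:V\to W$ with $|W|\le N$, some seed satisfies
\[
\comp(Z^\gamma/\pi)\le\comp(Z/\pi)+|W|/K^C .
\]
\end{lemma}

\begin{proof}
Cut $Z$ into blocks of $K^3$ members, treating missing members as identities. Let $\kappa=2^{3/\eta}$, so that a position in a block has $\log_2Q$ digits in base $\kappa$. A \emph{label} $\sigma$ consists of one subset of $\{0,\dots,\kappa-1\}$ for each digit. In each block, multiply in order the members all of whose digits lie in the corresponding subsets. These products form a list $Z_\sigma$ of cost $\tO(\cost(Z))$.

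\medskip\noindent\textbf{A label crosses a cut with probability at least $1/Q$:}
Let $S\subseteq W$ not be a union of components of $Z/\pi$. Let $\Gamma$ be the group of permutations that preserve $\pi^{-1}(S)$. Some member of $Z$ is outside $\Gamma$.

If one of $g_1,\dots,g_\kappa$ is outside $\Gamma$, then so is the product of a random subsequence, with probability at least $1/2$. Indeed, take the last $g_j\notin\Gamma$ and fix all the other choices. The products with and without $g_j$ cannot both lie in $\Gamma$. The product in a block is obtained by $\log_2Q$ nested operations of this kind, starting from the least significant digit, and each uses a fresh subset. So with probability at least $1/Q$ a member of $Z_\sigma$ is outside $\Gamma$. In that case an edge of $Z_\sigma/\pi$ leaves $S$.

\medskip\noindent\textbf{Independent labels:}
Start with the empty graph on $W$, and add the graphs $Z_\sigma/\pi$ for independent labels. Each new edge lies within a component of $Z/\pi$. If there are currently $x$ more components than in $Z/\pi$, then at least $x$ of them can serve as $S$ above. The next label reduces the expected excess by at least $x/(2Q)$. After $k=\lceil2Q\ln(2N)\rceil$ labels, the excess is zero with probability at least $1/2$.

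\medskip\noindent\textbf{A short seed:}
Associate with a graph on $W$ the span in $\mathbb{R}^W$ of the vectors $e_x-e_y$ over its edges $\{x,y\}$. Its dimension is $|W|$ minus the number of components. Apply Lemma \ref{lem:span} to the space $E$ of $Z/\pi$ and the spaces $E_\sigma$ of $Z_\sigma/\pi$. A batch of $Q^3$ pairwise independent labels multiplies the expected excess by at most $2k/Q^3\le1/Q$, and it is described by $2\kappa\log_2Q$ bits. Let $\gamma$ describe $C/\eta$ independent batches, and let $Z^\gamma$ be the concatenation of their lists. The expected excess is at most $|W|/K^C$.
\end{proof}

\subsection{Algorithm and Analysis}

\paragraph{The hierarchy.}
We construct sets $V_0\supseteq V_1\supseteq\cdots$. The set $V_\ell$ is partitioned into ordered \emph{groups} of at most $K$ points, each contained in a component of $G$. The first members of the groups form $V_{\ell+1}$, and each is the \emph{parent} of all members of its group. A \emph{group query} on $x\in V_\ell$ returns the position of $x$ in its group, or the member $x[a]$ at a requested position $a$ if there is one. The \emph{cell} of $x\in V_\ell$ is the set of its descendants in $V_0$.

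A component of $G$ is \emph{active at level $\ell$} if it contains at least two points of $V_\ell$. Those points are also called active, and $n_\ell$ is the total number of them. Put
\[
L=3/\eta,\qquad N_\ell=N(Q/K)^\ell,\qquad A_\ell=K^7N^{4\eta}D\tau\,(K^2Q^4)^\ell ,
\]
and let $h$ be least such that $N_h<1$. This is a constant. For each $\ell<h$ we also construct a list $Y_\ell$ on $V_\ell$. We maintain three invariants.
\begin{enumerate}
\item[(I1)] A group query on $V_{\ell-1}$ takes time at most $A_\ell$.
\item[(I2)] $n_\ell\le N_\ell$.
\item[(I3)] $\comp(Y_\ell)\le\comp(G)+N_\ell/K^{L+1}$.
\end{enumerate}

\paragraph{Standard lists.}
Let $Z$ be a list on $V_\ell$. For $z\in Z$ and $a,a'\in[K]$, consider the partial injection on $V_{\ell+1}$ that sends $x$ to $y$ when $z(x[a])=y[a']$. It and its inverse are computed with $O(1)$ group queries and one evaluation of $z$ or $z^{-1}$. Splitting all these maps by Lemma \ref{lem:split} gives a list on $V_{\ell+1}$, the \emph{lift} of $Z$. Apart from loops and multiplicities, its graph is the graph of $Z$ with the groups contracted.

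We always thin with $C=L+2$. A \emph{standard list} on $V_0$ is obtained from the $D$ input matchings by thinning until the length is at most $K^3$, and then thinning once more. A standard list on $V_{\ell+1}$ is obtained from one on $V_\ell$ by lifting and then thinning once. Each $Y_\ell$ will be a standard list with its own seeds for \emph{all} of its thinnings. Members of standard lists keep every point in its component of $G$.

\begin{lemma}\label{lem:cost}
Assume (I1) up to level $\ell$. For any seeds, a standard list on $V_\ell$ has length $O(Q^3)$ and involves $O(1)$ thinnings. Every list on $V_j$ that occurs in its construction has cost at most $K^3A_j$. For $j=0$ the cost is at most $A_0/K^6$.
\end{lemma}

\begin{proof}
Thinning a list longer than $K^3$ shortens it by a factor of at least $K^2$. So there are at most $1+\log_KN$ thinnings on $V_0$, and each multiplies the cost by at most $Q^4$. The cost stays below $KN^{4\eta}D\tau=A_0/K^6$.

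The lift of a standard list on $V_j$ has length $\tO(K^2Q^3)\le K^3$ and cost $\tO(K^2)(K^3A_j+Q^3A_{j+1})$. After thinning, the length is $O(Q^3)$ and the cost is $\tO(K^3/Q+K^2Q^6)A_{j+1}\le K^3A_{j+1}$.
\end{proof}

The next lemma provides the tools for measuring the quality of a seed.

\begin{lemma}\label{lem:count}
Assume (I1) up to level $\ell$ and (I2) below level $\ell$.
\begin{enumerate}
\item[(a)] Let $x,y\in V_\ell$, and let $Z$ be a list on $V_j$ of cost at most $K^3A_j$, where $j\le\ell$. In time $O(K^3A_\ell)$ one can count the triples $(x',y',z)$ such that $x',y'\in V_j$ descend from $x,y$ respectively, $z\in Z$, and $z(x')=y'$.
\item[(b)] The active points of $V_\ell$ can be enumerated in time $O(K^4N_\ell A_\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), recurse on the at most $K^2$ pairs of children, and evaluate all of $Z$ on reaching level $j$. Since $A_i/K^{2i}$ grows geometrically with $i$, the time is
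\[
\sum_{i=j+1}^{\ell}K^{2(\ell-i)}\,O(K^2A_i)+K^{2(\ell-j)}\,O(K^3A_j)=O(K^3A_\ell).
\]

For (b), note that $x\in V_i$ is inactive exactly when no edge of $G$ leaves its cell. This holds exactly when the count in (a), for $y=x$ and the input matchings, is $D$ times the size of the cell. The size is found by a simpler recursion, so the test takes time $O(K^3A_i)$.

Now go through $V_0$. For each $x$, and for $i=0,1,\dots,\ell$ in turn, discard $x$ unless it belongs to $V_i$ and is active there. At most $N_{i-1}\le KN_i$ points reach stage $i\ge1$. Since $N_iA_i$ grows geometrically, the total time is $O(K^4N_\ell A_\ell)$.
\end{proof}

\begin{lemma}[Choosing a list]\label{lem:choose}
Let $\ell<h$, and assume (I1) and (I2) up to level $\ell$. Seeds for a standard list $Y_\ell$ satisfying (I3) can be found in time $K^{O(1)}N_\ell^2A_\ell$.
\end{lemma}

\begin{proof}
Restrict all lists to the components that are active at level $\ell$. Let $W$ be the set of active points of $V_\ell$, and let $\pi$ map each point to its ancestor in $W$. Put $q=K^{L+2}$. For a list $Z$ on some $V_j$ with $j\le\ell$, let $\nu(Z)$ be the number of components of $Z/\pi$ with at most $q$ vertices. Then
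\[
\nu(Z)\le\comp(Z/\pi)\le\nu(Z)+n_\ell/q .
\]

Follow the construction of a standard list from the input matchings upward. At each thinning, try all seeds and keep the first one that minimizes $\nu(Z^\gamma)$. By Lemma \ref{lem:thin} and the inequality above, this increases $\comp(Z/\pi)$ by at most $2n_\ell/q$. Lifting does not change it. Initially it equals the number of active components, because each cell lies within a component. The total increase is $O(n_\ell/q)\le N_\ell/K^{L+1}$. An inactive component has just one point of $V_\ell$, so (I3) follows.

To compute $\nu$, apply Lemma \ref{lem:small} at each point of $W$, ignoring loops and multiplicities. We answer a query of that lemma by enumerating $W$ and testing each point for adjacency with Lemma \ref{lem:count}(a), in both directions. This takes time $O(K^4N_\ell A_\ell)$. There are $K^{O(1)}N_\ell$ queries for each of $K^{O(1)}$ seeds.
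\end{proof}

\begin{lemma}[Choosing the groups]\label{lem:group}
Let $\ell<h$, and assume (I1)--(I3) up to level $\ell$. A seed that defines groups on $V_\ell$ satisfying (I1) and (I2) at level $\ell+1$ can be found in time $K^{O(1)}N_\ell A_\ell$.
\end{lemma}

\begin{proof}
Let $j=\max(0,\ell-L)$, $i=\ell-j$ and $b=K^{i+1}$. We have
\begin{equation}\label{eq:lag}
N_j\le K^iN_\ell\qquad\text{and}\qquad K^{2i+6}\cost(Y_j)\le A_\ell .
\end{equation}
For $j=0$, the second inequality follows from $\cost(Y_0)\le A_0/K^6$. For $j>0$ we have $i=L$, and it follows from $\cost(Y_j)\le K^3A_j$ and $Q^{4L}=K^{12}$.

Split $Y_j$ into $\Delta=\tO(Q^3)\le K$ matchings on $V_j$. Let $\rho$ be the tour of Lemma \ref{lem:tour} for these matchings and $b$. The darts $(x,1)$ with $x\in V_\ell$ are called \emph{items}, and we identify them with the points of $V_\ell$. To test whether $(x,1)$ is an item, check membership of $x$ in $V_{j+1},\dots,V_\ell$ by group queries, stopping at the first failure.

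\medskip\noindent\textbf{Weights:}
Some darts are much more expensive than others, so we cut the tour according to running time. Let $\Lambda=K^2Q^2A_\ell$. For a dart $\omega$, measure with a counter the time taken to compute $\rho(\omega)$ and $\rho^{-1}(\omega)$ and to test whether $\omega$ is an item. Divide by $\Lambda$ and round up to a positive multiple of $K^{-L-2}$. Call the result $w(\omega)$. By Lemma \ref{lem:tour}(a) and \eqref{eq:lag}, the measured time is
\[
\tO(K^5b^2)\cost(Y_j)+O(A_\ell)=\tO(KA_\ell).
\]
Hence $w(\omega)\le1$ for every seed.

\medskip\noindent\textbf{Anchors:}
A second, independent part of the seed defines a hash function $\varphi$ on darts, using the field with $K^{2L+8}$ elements. Read the bits of a dart's name as the coefficients of a polynomial, and evaluate it at a random point. Apply a random polynomial of degree less than $2/\eta$ to this fingerprint, and read the result as a binary fraction $\varphi(\omega)\in[0,1)$. Call $\omega$ an \emph{anchor} if $\varphi(\omega)<w(\omega)$.

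Once $\rho$ is fixed, $\omega$ is an anchor with probability $w(\omega)$. A set of darts whose weight is between $Q$ and $Q+1$ has at most $2QK^{L+2}$ members. Their fingerprints are distinct except with probability $1/K$, and then their hash values are $(2/\eta)$-wise independent. By Fact \ref{fact:tail}, the set has no anchor with probability at most $1/K+O(Q^{-1/\eta})=O(1/K)$.

\medskip\noindent\textbf{The groups:}
Cut the cycles of $\rho$ just before each anchor, and cut a cycle with no anchor just before its least dart. Call the pieces \emph{segments}. A segment is \emph{short} if its weight is at most $4Q$. The items of a short segment are grouped $K$ at a time in their order along it, and the last group may be smaller. Every other item is a group by itself.

\medskip\noindent\textbf{Every seed satisfies (I1):}
To answer a group query, scan along $\rho$ in both directions to find the ends of the segment, noticing if the scan comes back to its start. Give up once the distinct darts found in the segment weigh more than $4Q$. A constant number of such scans answers the query. The time is $\tO(Q\Lambda)\le Q^2\Lambda=A_{\ell+1}$.

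\medskip\noindent\textbf{Some seed satisfies (I2):}
Let $c$ be the number of components active at level $\ell$, and let $U$ be the set of points of $V_j$ in them. Then $|U|\le N_j$. All the counts below refer to these components.

By (I3), the graph $Y_j$ has at most $c+N_j/K^{L+1}$ components in $U$. By Lemma \ref{lem:tour}(c) and \eqref{eq:lag}, the expected number of cycles of $\rho$ is at most $c+3N_\ell/K$.

By Lemma \ref{lem:tour}(b) and \eqref{eq:lag}, the expected total time to evaluate $\rho$ and $\rho^{-1}$ on all darts is
\[
\tO(K^6bN_j)\cost(Y_j)=\tO(KN_\ell A_\ell).
\]
In the item tests, membership in $V_k$ is checked only for active points of $V_{k-1}$. So these checks take total time $O(\sum_{k=j+1}^{\ell}N_{k-1}A_k)=O(KN_\ell A_\ell)$. Rounding adds at most $\Delta|U|K^{-L-2}\le N_\ell/K$ to the total weight. The expected number of anchors equals the expected total weight, and is therefore $O(N_\ell/K)$.

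Next consider an item on a cycle of weight more than $4Q$. Take the shortest arc of weight at least $Q$ that ends at the item, and the shortest such arc that begins just after it. If both contain anchors, the item lies in a short segment. So the expected number of items outside short segments is $O(N_\ell/K)$.

The number $g$ of groups is at most $n_\ell/K$, plus the number of segments, plus the number of items outside short segments. The number of segments is at most the number of cycles plus the number of anchors. Thus $\E[g-c]=O(N_\ell/K)$. A component with $x$ groups contributes $x-1$ to $g-c$. It contributes $x$ to $n_{\ell+1}$ if $x\ge2$, and nothing otherwise. Hence $n_{\ell+1}\le2(g-c)$, and some seed has $n_{\ell+1}=O(N_\ell/K)\le N_{\ell+1}$.

\medskip\noindent\textbf{Finding the seed:}
Since (I1) holds for every seed, Lemma \ref{lem:count}(b) computes $n_{\ell+1}$ for each of them in time $K^{O(1)}N_\ell A_\ell$. Keep the first seed that minimizes $n_{\ell+1}$.
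\end{proof}

\begin{algorithm}[ht]
\caption{Deterministic log-space connectivity for a union of matchings.}\label{alg:main}
\begin{algorithmic}[1]
\For{$\ell=0,1,\dots,h-1$}
\State Find and store the seeds of $Y_\ell$ (Lemma \ref{lem:choose}).
\State Find and store the seed of the groups on $V_\ell$ (Lemma \ref{lem:group}).
\EndFor
\State Answer ``connected'' if and only if $s$ and $t$ have the same ancestor in $V_h$.
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem \ref{thm:core}]
We analyze Algorithm \ref{alg:main}.

\medskip\noindent\textbf{Correctness:}
The invariants hold by induction. Since $n_h\le N_h<1$, every component contains exactly one point of $V_h$, and this point is the ancestor of all the others.

\medskip\noindent\textbf{Space:}
We store constantly many seeds. Each routine keeps a constant number of names, counters and seeds of its own. A list on $V_\ell$ calls only the previous list in its construction and group queries on $V_{\ell-1}$. A group query on $V_\ell$ calls only a list $Y_j$ with $j\le\ell$ and group queries on lower levels. The searches add constantly many further layers of calls. So the call stack has constant depth, and the space is $O(\log N)$.

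\medskip\noindent\textbf{Time:}
For $\ell<h$ we have $N_\ell\ge1$, and so $Q^\ell\le N^{\eta/(1-\eta)}\le N^{2\eta}$. The total time is
\[
K^{O(1)}\sum_{\ell<h}N_\ell^2A_\ell=K^{O(1)}N^{2+4\eta}D\tau\sum_{\ell<h}Q^{6\ell}\le K^{O(1)}N^{2+16\eta}D\tau .
\]
Choose $\eta\le\varepsilon/17$. The exponent of $K$ depends only on $\eta$, so we can now choose $\delta$ small enough that this power of $K$ is $O(N^\eta)$.

\medskip\noindent\textbf{Printing a walk:}
Every list evaluation, and every group query that returns a point, can also print a walk in $G$ from its input to its output. It first computes the output, and then repeats in printing mode the calls that lead there. For a product these are its factors. For a lifted matching that moves its input, they are a group query, one evaluation of $z$ or $z^{-1}$, and another group query. For a group query they are the moves of $Y_j$ along the segment between the two items. This costs a constant factor in time for each of the constantly many layers of calls. We print the walks from $s$ up to the common ancestor and from there down to $t$.
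\end{proof}

\subsection{Why we cannot try all seeds at once}

The seeds have total length $O(\log N)$, with a large hidden constant. Enumerating them jointly would give a log-space algorithm with a large exponent again. Algorithm \ref{alg:main} avoids this because it judges each seed by a count that depends only on that seed and on seeds already stored. This is the reason for choosing all the thinnings of $Y_\ell$ afresh. They only have to preserve connectivity among the cells of level $\ell$, and those cells are already known.

\section{Algorithms for Connectivity}

\subsection{Undirected Graphs}

To prove Theorem \ref{thm:main}, we represent the input by about $m/n$ matchings on $O(n)$ points. Let $\Delta=\lceil(m+n)/n\rceil$. As in \cite{Kos}, cut each adjacency array into \emph{chunks} of $\Delta$ consecutive entries, where the last chunk may be shorter. An isolated vertex gets one empty chunk. Define a graph $G'$ on the chunks. Consecutive chunks of a vertex are adjacent. For each edge $\{u,v\}$, the chunk of $u$ containing $v$ is adjacent to the chunk of $v$ containing $u$. The graph $G'$ has between $n$ and $3n$ vertices. Its components correspond to those of $G$, and its walks project to walks in $G$.

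\begin{lemma}\label{lem:cover}
For every constant $k\ge2$, the graph $G'$ is a union of $\tO(n^{1/k}\Delta)$ matchings, each of which can be evaluated in time $\tO(n^{1/k})$ and space $O(\log n)$.
\end{lemma}

\begin{proof}
We give each edge a label from which either endpoint can recover the other. Take a prime $p$ with $n^{1/k}\le p=O(n^{1/k})$, and write each vertex $v$ in base $p$ as $v_1\cdots v_k$. The \emph{profile} of an entry $v$ in a chunk $S$ is $e=(e_0,\dots,e_k)$, where
\[
e_i=\big\lfloor\log_2|\{v'\in S:\ v'\text{ and }v\text{ have the same first }i\text{ digits}\}|\big\rfloor .
\]
Profiles are nonincreasing sequences with values in $[0,\log_2\Delta]$, so there are $\tO(1)$ possible profiles. Put $q_i=16k\cdot2^{e_{i-1}-e_i}$. For $\alpha\in\{1,\dots,p-1\}$ define
\[
\code_{\alpha,e}(v)=\big((\alpha v_i\bmod p)\bmod q_i\big)_{i=1}^k .
\]
Since $\prod_iq_i\le M:=(16k)^k\Delta$, we may regard a code as an element of $\mathbb{Z}_M$.

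The decoder $\Dec(S,\alpha,e,c)$ builds an entry one digit at a time. At digit $i$ it tries all $p$ extensions of its current prefix. It keeps an extension if the new digit has the hash value prescribed by $c$ and the number of entries of $S$ with the extended prefix lies in $[2^{e_i},2^{e_i+1})$. It fails if $c$ is not a valid code, or if it does not keep exactly one extension. Since $S$ is sorted, binary search does all this in time $\tO(p)$.

Suppose that $v\in S$ has profile $e$. At digit $i$, fewer than $2^{e_{i-1}+1-e_i}=q_i/(8k)$ extensions of $v_1\cdots v_{i-1}$ pass the counting condition. For random $\alpha$, two distinct digits have the same hash value with probability at most $2/q_i$ \cite{FKS}. So the decoder recovers $v$ from its code for at least three quarters of all $\alpha$.

For each $\alpha$, each pair of profiles $e,e'$, and each $\chi\in\mathbb{Z}_M$, define a partial map on chunks. Given a chunk $S$ of $u$, compute
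\[
v=\Dec(S,\alpha,e,\chi-\code_{\alpha,e'}(u)),
\]
and let $S'$ be the chunk of $v$ containing $u$. Map $S$ to $S'$ provided that
\[
u=\Dec(S',\alpha,e',\chi-\code_{\alpha,e}(v)).
\]
This map uses only edges of $G'$. Exchanging $e$ and $e'$ gives its inverse, so it is injective.

Every edge $\{u,v\}$ is covered by one of these maps. Take the true profiles, an $\alpha$ for which both decoders succeed, and $\chi=\code_{\alpha,e}(v)+\code_{\alpha,e'}(u)$. One more partial injection sends each chunk to the next chunk of the same vertex. Lemma \ref{lem:split} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:core}, with $\varepsilon/2$, to the matchings of Lemma \ref{lem:cover}. The time is $\tO(n^{2+\varepsilon/2+2/k}\Delta)$. For $k>4/\varepsilon$ this is $O((m+n)\,n^{1+\varepsilon})$.
\end{proof}

If the arrays are not sorted, the $i$-th smallest neighbor of a vertex can be found by binary search on its value, with $O(\log n)$ scans of the array. This gives the bounds for unsorted arrays stated in the introduction.

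\subsection{Simple Paths and Eulerian Graphs}

A directed graph is Eulerian if the indegree of every vertex equals its outdegree. We assume that it is given by sorted arrays of in-neighbors and of out-neighbors.

\begin{proof}[Proof of Corollary \ref{cor:euler}]
The algorithm of Theorem \ref{thm:main} is deterministic, so its walk can be replayed. Starting at $s$, repeatedly move to the vertex that follows the last occurrence of the current vertex, and stop at $t$. This produces a simple path with at most $n$ replays.

In an Eulerian graph, send the $i$-th arc entering a vertex to the $i$-th arc leaving it, as in \cite{GL}. This permutation partitions the arcs into closed directed trails. An arc can therefore be traversed backward by following the rest of its trail, so reachability is the same as connectivity with directions ignored.

Form the undirected graph with vertices $(v,0)$ and $(v,1)$, an edge between these two for each $v$, and an edge from $(u,0)$ to $(v,1)$ for each arc $(u,v)$. Its sorted arrays can be simulated with logarithmic overhead, so Theorem \ref{thm:main} decides reachability. To obtain a directed walk, find a simple path in this graph and replace each arc used backward by the rest of its trail. The replacements take $\tO(nm)$ further time.
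\end{proof}

\section{Discussion}

On dense graphs the Metropolis walk is faster than the simple random walk, and our algorithm does not match it.

\begin{prob}
Can undirected connectivity be decided in deterministic logarithmic space and time $O(n^{2+\varepsilon})$ on graphs of every density?
\end{prob}

The exponent $2$ enters our proof in three places: the tour, the lift, and the comparison of all pairs of cells. Improving it would seem to require a new idea for each.

\begin{prob}
Is there a deterministic log-space algorithm for graphs of bounded degree that runs in time $O(n^{2-c})$ for some $c>0$?
\end{prob}

Finally, we lose a factor of $n$ in turning the walk into a simple path.

\begin{prob}
Can a simple path, or a spanning forest, be found within the bounds of Theorem \ref{thm:main}?
\end{prob}

\appendix

\section{Recognizing Small Components}\label{app:small}

\begin{proof}[Proof of Lemma \ref{lem:small}]
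An exploration sequence directs a walk by giving, at each vertex, the offset of the outgoing edge from the incoming edge. Reingold \cite[Section 5]{Rei} constructs, in space $O(\log q)$, an exploration sequence of length $q^{O(1)}$ that visits every vertex of every connected $3$-regular multigraph with at most $q^2$ vertices. It works from any starting edge and for any local ordering of the edges.

If $x$ is isolated we are done. Otherwise replace each vertex of degree $d$ by a cycle of length $d$, with one original edge at each new vertex. A move in the resulting $3$-regular multigraph takes $O(1)$ queries. Follow the sequence from a copy of $x$, and let $S$ be the set of original vertices visited. If the component of $x$ has at most $q$ vertices, then it equals $S$.

So the component has at most $q$ vertices exactly when $|S|\le q$, every vertex of $S$ has degree less than $q$, and all neighbors of vertices of $S$ lie in $S$. We check these conditions, and whether $x=\min S$, by replaying the walk $q^{O(1)}$ times.
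\end{proof}

\section{Pairwise Independent Subspaces Nearly Span}\label{app:span}

The proof rescales the subspaces, in the spirit of \cite{Bar,For}, and then applies a second moment bound. Moment bounds are used for sparsification under limited independence in \cite{DMVZ}. The rescaling occurs only in the analysis.

\begin{proof}[Proof of Lemma \ref{lem:span}]
The hypothesis passes to quotients of $E$, so we may assume $F_0=0$. We use induction on $d=\dim E$, the case $d=0$ being trivial. Identify $E$ with $\mathbb{R}^d$. The dimension of a span is at most the sum of the dimensions, so $\E\dim E_\sigma\ge d/(2k)$.

\medskip\noindent\textbf{Rescaling:}
We find a nonzero positive semidefinite matrix $M$, a number $\lambda\ge1/(2k)$, and matrices $M_\sigma$ such that
\begin{equation}\label{eq:scale}
0\preceq M_\sigma\preceq M,\qquad\operatorname{range}M_\sigma\subseteq E_\sigma,\qquad\E M_\sigma=\lambda M .
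\end{equation}
Fix $\theta>0$. For a positive semidefinite $M$ of trace one, put $A=M+\theta I$. Let $\Pi_\sigma$ be the orthogonal projection onto $A^{-1/2}E_\sigma$, and let $A_\sigma=A^{1/2}\Pi_\sigma A^{1/2}$. Then $0\preceq A_\sigma\preceq A$, and the range of $A_\sigma$ is $E_\sigma$. The matrix $\E A_\sigma$ is nonzero and depends continuously on $M$. By Brouwer's theorem the map $M\mapsto\E A_\sigma/\tr(\E A_\sigma)$ has a fixed point, at which $\E A_\sigma=\lambda M$ for some $\lambda>0$. Multiplying by $A^{-1}$ and taking traces gives
\[
\frac{d}{2k}\le\E\dim E_\sigma=\lambda\tr(A^{-1}M)\le\lambda d .
\]
Now let $\theta\to0$ along a sequence on which $M$, $\lambda$ and all the $A_\sigma$ converge. The limits satisfy \eqref{eq:scale}.

\medskip\noindent\textbf{Second moment:}
Let $F$ be the range of $M$. It contains the range of each $M_\sigma$, and $M$ is invertible on it. On $F$ define $X_\sigma=M^{-1/2}M_\sigma M^{-1/2}$. Then $0\preceq X_\sigma\preceq I$ and $\E X_\sigma=\lambda I$. Let $X$ be the average of $X_{\sigma_1},\dots,X_{\sigma_J}$. By pairwise independence,
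\[
\E\tr\big((X-\lambda I)^2\big)\le\frac{\E\tr(X_\sigma^2)}{J}\le\frac{\lambda\dim F}{J}.
\]
Each zero eigenvalue of $X$ contributes $\lambda^2$ to the trace on the left. So the expected dimension of its kernel is at most $\dim F/(\lambda J)\le(2k/J)\dim F$.

Let $S=E_{\sigma_1}+\dots+E_{\sigma_J}$. The space $S\cap F$ contains the range of $\sum_jM_{\sigma_j}$, whose dimension is the rank of $X$. Hence the expected codimension of $S\cap F$ in $F$ is at most $(2k/J)\dim F$. By induction, the expected codimension of the image of $S$ in $E/F$ is at most $(2k/J)(d-\dim F)$. These two codimensions add up to $\codim S$.
\end{proof}

\end{document}
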